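# The dimension of the escaping set of an arbitrary transcendental entire function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the escaping set of every transcendental entire function has packing dimension 2, answering a question of Bergweiler and Rempe. We also prove that it has Hausdorff dimension 2 for every transcendental entire function of finite order. More generally, the sharp lower bound $1+1/q$, known for the Eremenko–Lyubich class, holds with no assumption on the singular values or on the regularity of growth. The results hold for the fast escaping set, and for the Julia set if there is no multiply connected Fatou component. They extend to meromorphic functions with a direct tract.

## 1. Introduction

Let $f$ be a transcendental entire function, with Fatou set $F(f)$, Julia set $J(f)$ and maximum modulus $M(r)$. The *escaping set* and the *fast escaping set* (see [RS2]) are
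$$I(f)=\{z: f^n(z)\to\infty\},\qquad A(f)=\{z:\ \exists\, l\ \ \forall n\ \ |f^{n+l}(z)|\ge M^n(R_0)\}\subset I(f).$$
Here $M^n$ is the $n$-th iterate of $M$, and $R_0$ is any number such that $M(r)>r$ for $r\ge R_0$. We write $\dim_H$ and $\dim_P$ for Hausdorff and packing dimension, and put
$$q=\max\Big\{1,\ \limsup_{r\to\infty}\frac{\log\log\log M(r)}{\log\log r}\Big\}\in[1,\infty]. \tag{1}$$
Every function of finite order has $q=1$. The Eremenko–Lyubich class $\mathcal B$ consists of the transcendental entire functions whose set of finite singular values is bounded.

### Previous results

*Hausdorff dimension.* McMullen [Mc] proved that $\dim_H I(f)=\dim_H J(f)=2$ for $f(z)=\lambda e^z$. Barański [Ba] and Schubert [Sc] extended this to all $f\in\mathcal B$ of finite order. Bergweiler, Karpińska and Stallard [BKS] proved $\dim_H I(f)\ge 1+1/q$ for $f\in\mathcal B$, and more generally for functions with a logarithmic tract.

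Without a logarithmic tract, dimension 2 has been obtained under additional hypotheses. Bergweiler and Karpińska [BeK] assume the regularity condition $c_1\log M(r)\le\log M(c_2r)\le c_3\log M(r)$ for large $r$, with $c_1,c_2,c_3>1$. Sixsmith [Si] treats a family of functions of genus zero with zeros in a sector.

*Packing dimension.* Rippon and Stallard [RS1] proved $\dim_P J(f)=2$ for $f\in\mathcal B$. Bergweiler [Be2] proved $\dim_P I(f)=2$ under the growth condition
$$\liminf_{r\to\infty}\frac{\log\log M(r)}{\log\log r}=\infty. \tag{2}$$
If in addition there is no multiply connected Fatou component, he proved $\dim_P(I(f)\cap J(f))=2$. In their survey, Bergweiler and Rempe [BR, Section 9] ask whether $\dim_P I(f)=2$ for every transcendental entire function.

### New results

We remove the hypotheses on tracts, zeros, regularity and lower growth.

**Theorem A.** *Let $f$ be any transcendental entire function, and let $N$ be an open set that meets $J(f)$.*

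1. *$\dim_P (A(f)\cap N)=2$.*
2. *If $q<\infty$, then $\dim_H(A(f)\cap N)\ge 1+1/q$.*
3. *If $f$ has no multiply connected Fatou component, both statements hold with $A(f)\cap J(f)$ in place of $A(f)$.*

**Corollary B.** *Every transcendental entire function of finite order satisfies $\dim_H I(f)=2$. It either has a multiply connected Fatou component or satisfies $\dim_H J(f)=2$.*

These results are sharp in the following respects.

- The bound $1+1/q$ is best possible already in $\mathcal B$, by examples of Stallard [St]; see [BKS].
- Without a growth restriction, $\dim_H I(f)=1$ can occur [ReS].
- The hypothesis in part 3 cannot be dropped. Bishop [Bi] constructed functions, which can be taken of order zero, with $\dim_H J(f)=\dim_P J(f)=1$.

Bishop's examples, and those of Burkart [Bu] with $1<\dim_P J(f)<2$, have multiply connected Fatou components. Theorem A shows that every example with $\dim_P J(f)<2$ must have one.

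Following [BRS], a *direct tract* of a meromorphic function $f$ is an unbounded domain $\Omega$, with piecewise smooth boundary and unbounded complement, such that $f$ has no poles in $\overline\Omega$, $|f|>R$ in $\Omega$ and $|f|=R$ on $\partial\Omega$, for some $R>0$.

**Theorem C.** *Let $f$ be meromorphic in $\mathbb C$ with a direct tract $\Omega$. Define $q$ by (1), using the maximum modulus of $f$ in $\Omega$. Then $\dim_P I(f)=2$, and $\dim_H I(f)\ge1+1/q$ if $q<\infty$. In particular, $\dim_H I(f)=2$ if $f$ has finite order. The same holds for $I(f)\cap J(f)$, unless $\Omega\cap F(f)$ contains arbitrarily large circles centred at $0$.*

### Method and credit

We use the scheme that Barański and Karpińska [BaK] developed for non-autonomous exponential iteration. Orbits are coded by the annuli they visit. A measure is built on the resulting tree, and constant losses at each step are harmless because the expansion tends to infinity. Within one generation, the mass of a disc grows quadratically in the radius up to the width of a thin tube, and linearly after that. The packing dimension is read off at the ends of generations, and the Hausdorff dimension at the crossover scale.

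Two further ingredients make this scheme work for an arbitrary function.

The first is a Wiman–Valiron type statement that holds on most of a large disc, rather than on all of a small one (Proposition 4). It is normalised by the derivative of $\log M(e^t)$, rather than by $\log M$ or the Nevanlinna characteristic. This is why (2) is not needed. The use of the Riesz decomposition near a maximum point, and of the integrality of the Riesz mass, comes from [BRS]. Estimates of $f'/f$ outside sets of small area were used in [BeK, Be2], and chains of discs around maximum points in [BKS].

The second is that, in our tree, the annulus occupied by an orbit determines its whole previous annular itinerary (Lemma 7). It follows that typical orbits avoid the annuli where $M$ grows too irregularly. This replaces the regularity hypotheses.

## 2. The general statement

Throughout, $D(z,r)$ is an open disc. Let $R>0$, let $\Omega\subset\mathbb C$ be open, and let $f$ be continuous on $\overline\Omega$ and holomorphic in $\Omega$, with $|f|>R$ in $\Omega$ and $|f|=R$ on $\partial\Omega$. The function
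$$U=\log|f|\ \text{ in }\Omega,\qquad U=\log R\ \text{ in }\mathbb C\setminus\Omega$$
is continuous and subharmonic in $\mathbb C$. From now on $M(r)=\exp\max_{|z|=r}U(z)$, and $q$ is given by (1). We assume that
$$\frac{\log M(r)}{\log r}\to\infty\qquad(r\to\infty). \tag{3}$$

**Theorem 1.** *There are arbitrarily large $r_0$ for which there is a compact set $K\subset\Omega$ with the following properties.*

* (a) *$f^n(z)\in\Omega$ and $|f^n(z)|\ge M^n(r_0)$ for all $z\in K$ and $n\ge0$.*
* (b) *If $N$ is a neighbourhood of a point of $K$, then for every large $n$ there is a domain $V_n\subset N$ on which $f^n$ is defined, such that $f^n(V_n)$ contains a circle $\{|w|=r_n\}$, where $r_n\to\infty$.*
* (c) *$\dim_PK=2$.*
* (d) *If $q<\infty$, then $\dim_HK\ge1+1/q$.*

We work in logarithmic coordinates. Put
$$u(z)=U(e^z),\qquad B(t)=\max_{\operatorname{Re}z=t}u(z)=\log M(e^t),\qquad a(t)=B'_+(t).$$
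The function $u$ is continuous, subharmonic and $2\pi i$-periodic, and $e^z\in\Omega$ if and only if $u(z)>\log R$. The function $B$ is convex and nondecreasing, and $B\ge\log R$. Its right derivative $a$ is nondecreasing, and $a(t)\to\infty$ by (3).

We use standard potential theory [Ra] and the following fact [F, Proposition 2.3].

**Lemma 2.** *Let $\nu$ be a Borel probability measure on a compact set $E\subset\mathbb C$. If
$$\liminf_{r\to0}\frac{\log\nu(D(x,r))}{\log r}\ge s$$
for $\nu$-almost every $x$, then $\dim_HE\ge s$. If this holds with $\limsup$ in place of $\liminf$, then $\dim_PE\ge s$.*

## 3. Inverse branches near a maximum point

**Lemma 3.** *Let $v\ge0$ be continuous and superharmonic in $D(z_0,4h)$. Let $\mu$ be the restriction of the measure $-\Delta v/2\pi$ to $D(z_0,3h)$. Then $\mu(\mathbb C)\le4v(z_0)$, and
$$-v(z)=H(z)+\int\log|z-\zeta|\,d\mu(\zeta)\qquad\text{in }D(z_0,3h),$$
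where $H$ is harmonic and $|\nabla H|\le12v(z_0)/h$ in $D(z_0,2h)$.*

*Proof.* We may assume $z_0=0$ and $h=1$. By the Riesz decomposition, $v$ is the sum of a nonnegative harmonic function and the Green potential of $-\Delta v/2\pi$ in $D(0,4)$. Hence
$$v(z)=H_1(z)+\int\log\Big|\frac{16-\bar\zeta z}{4(z-\zeta)}\Big|\,d\mu(\zeta),$$
where $H_1$ is nonnegative and harmonic in $D(0,3)$. Taking $z=0$ gives $H_1(0)\le v(0)$ and $\mu(\mathbb C)\log(4/3)\le v(0)$. In $D(0,2)$, Harnack's inequality gives $|\nabla H_1|\le10v(0)$. In the same disc, the gradient of $\int\log|16-\bar\zeta z|\,d\mu(\zeta)$ has length at most $\frac3{10}\mu(\mathbb C)\le 2v(0)$. ∎

Fix $\delta=10^{-5}$. Call an interval $T=[\alpha,\beta]$ *flat* if $a(\beta)\le(1+\delta)a(\alpha)$, and write $a_T=a(\alpha)$. Let $|T|$ be the length of $T$, and let $\frac12T$ be the open interval with the same midpoint and half the length.

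**Proposition 4.** *Let $T=[\alpha,\beta]$ be flat. Put $a=a_T$ and $\ell=|T|$, and suppose that $\ell\le1$ and $a\ell\ge800$. Then there is a finite set $Z_T\subset\mathbb C$ with the following properties, where $k(z)=\lfloor u(z)\rfloor$.*

* (i) *The discs $D(z,60/a)$, $z\in Z_T$, are pairwise disjoint and lie in $\{y:\operatorname{Re}y\in\frac12T,\ |\operatorname{Im}y|<4\}$.*
* (ii) *$\#Z_T\ge10^{-7}(a\ell)^2$.*
* (iii) *$B(\alpha)<k(z)<B(\beta)$ for $z\in Z_T$.*
* (iv) *Each integer equals $k(z)$ for at most $a\ell$ points $z\in Z_T$.*
* (v) *For each $z\in Z_T$ there is a holomorphic map $\varphi:D(k(z),10)\to D(z,30/a)$ such that $e^{\varphi(y)}\in\Omega$, $f(e^{\varphi(y)})=e^y$, and*
$$\frac{|y-y'|}{2a}\le|\varphi(y)-\varphi(y')|\le\frac{2|y-y'|}{a}\qquad\text{for all }y,y'\in D(k(z),10).$$

*Proof.* Put $h=\ell/8$, $\sigma=30/a$ and $\kappa=10^{-3}$. Then $ah\ge100$ and $3\sigma<h$. Let $\tau$ be the midpoint of $T$. Choose $z_0$ with $\operatorname{Re}z_0=\tau$, $|\operatorname{Im}z_0|\le\pi$ and $u(z_0)=B(\tau)$. Define
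$$w(z)=u(z)-B(\tau)-a\operatorname{Re}(z-z_0).$$

*Step 1: a good set.* On $T$ we have $a\le B'_+\le(1+\delta)a$. Hence $B(t)-B(\tau)-a(t-\tau)\le4\delta ah$ for $t\in T$. So $v=4\delta ah-w$ is nonnegative and superharmonic in $D(z_0,4h)$, and $v(z_0)=4\delta ah$. By Lemma 3,
$$w(z)=H(z)+\int\log|z-\zeta|\,d\mu(\zeta)\qquad\text{in }D(z_0,3h). \tag{4}$$
Here $\mu$ is the Riesz measure $\Delta u/2\pi$ restricted to this disc, $\mu(\mathbb C)\le16\delta ah$, and $H$ is harmonic with $|\nabla H|\le48\delta a\le\kappa a$ in $D(z_0,2h)$. Put
$$Q(z)=\int\frac{d\mu(\zeta)}{|z-\zeta|},\qquad G=\{z\in D(z_0,h):\ Q(z)\le\kappa a,\ v(z)\le ah\}.$$
By Fubini's theorem, the area integral of $Q$ over $D(z_0,h)$ is at most $2\pi h\,\mu(\mathbb C)\le32\pi\delta ah^2$. By superharmonicity, that of $v$ is at most $\pi h^2v(z_0)=4\pi\delta ah^3$. Markov's inequality gives
$$\operatorname{area}G\ge(1-32\delta/\kappa-4\delta)\pi h^2\ge\pi h^2/2. \tag{5}$$

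On $G$ we have $|w|\le ah$, and so $|u-B(\tau)|\le2ah$. Both $B(\tau)-B(\alpha)$ and $B(\beta)-B(\tau)$ are at least $4ah$. Therefore
$$B(\alpha)+200\le u(z)\le B(\beta)-200\qquad(z\in G). \tag{6}$$
The inequality $|\log s-\log s'|\le|s-s'|(1/s+1/s')$ and (4) give
$$|w(z)-w(z')|\le(\kappa a+Q(z)+Q(z'))|z-z'|\le3\kappa a|z-z'|\qquad(z,z'\in G). \tag{7}$$

*Step 2: if $z\in G$, then $\mu(D(z,2\sigma))=0$ and $u>\log R$ in $D(z,2\sigma)$.* We first note that for every $d>0$,
$$\frac1\sigma\int_{2\sigma}^{3\sigma}\log^+\frac d{|d-r|}\,dr\le\frac{24\sigma}d.$$
Indeed, if $d\ge6\sigma$, the integrand is at most $r/(d-r)\le6\sigma/d$. If $d<6\sigma$, the left side is at most
$$\frac1\sigma\int_{-\sigma/2}^{\sigma/2}\log\frac{6\sigma}{|x|}\,dx=1+\log12<4.$$

Take $d=|z-\zeta|$ and integrate with respect to $\mu$. We find $r\in[2\sigma,3\sigma]$ such that
$$\int\log^+\frac{|z-\zeta|}{\big||z-\zeta|-r\big|}\,d\mu(\zeta)\le24\sigma Q(z)\le720\kappa<1.$$
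If $|y-z|=r$, then $|y-\zeta|\ge\big||z-\zeta|-r\big|$. So (4) and (6) give
$$u(y)\ge u(z)-(1+\kappa)ar-1\ge u(z)-100>\log R.$$

Thus, near the circle $|y-z|=r$, the function $f\circ\exp$ is holomorphic and zero-free, and $u=\log|f\circ\exp|$. By (4), the flux of $\nabla u$ through this circle is $2\pi\mu(D(z,r))$. The flux also equals the increment of $\arg (f\circ\exp)$ along the circle. Hence $\mu(D(z,r))$ is an integer. But
$$\mu(D(z,r))\le rQ(z)\le90\kappa<1,$$
so this integer is $0$. Hence $u$ is harmonic in $D(z,r)$, and $u>\log R$ there by the minimum principle.

*Step 3: inverse branches.* Let $z\in G$. By Step 2, $f\circ\exp$ has a holomorphic logarithm $\psi$ in $D(z,2\sigma)$. We choose it with $|\operatorname{Im}\psi(z)|\le\pi$. If $|y-z|\le\sigma$ and $\zeta\in\operatorname{supp}\mu$, then $|y-\zeta|\ge|z-\zeta|/2$. Since $\operatorname{Re}\psi=u$, differentiating (4) gives
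$$|\psi'(y)-a|=|\nabla w(y)|\le\kappa a+2Q(z)\le a/2.$$
Integrating along segments, we get
$$\tfrac a2|y-y'|\le|\psi(y)-\psi(y')|\le2a|y-y'|\qquad(y,y'\in\overline D(z,\sigma)).$$
So $\psi$ is injective on this disc, and $\psi(D(z,\sigma))\supset D(\psi(z),15)$. The last disc contains $D(k(z),10)$, because $|\psi(z)-k(z)|\le1+\pi<5$. Thus $\varphi=\psi^{-1}$ satisfies (v).

*Step 4: choice of $Z_T$.* Let $Z_T$ be a maximal subset of $G$ whose points have mutual distances at least $4\sigma$. The discs $D(z,2\sigma)$, $z\in Z_T$, are disjoint and lie in $D(z_0,2h)=D(z_0,\ell/4)$. This gives (i). The discs $D(z,4\sigma)$ cover $G$, so (5) gives $\#Z_T\ge h^2/(32\sigma^2)$, which implies (ii). Property (iii) follows from (6).

Finally, let $z\ne z'$ be points of $Z_T$ with $k(z)=k(z')$. By (7),
$$a|\operatorname{Re}(z-z')|\le1+3\kappa a|z-z'|\le\tfrac a2|z-z'|,$$
since $a|z-z'|\ge120$. Hence $|\operatorname{Im}(z-z')|\ge\frac12|z-z'|\ge2\sigma$. So at most $1+h/\sigma\le a\ell$ points of $Z_T$ share a value of $k$. This is (iv). ∎

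## 4. Flat intervals

Put $\gamma=\log(1+\delta)$. For large integers $m$, put
$$X_m=1+\log\frac{a(m+1)}{a(m)}.$$
The next lemma is a dyadic form of Borel's growth lemma.

**Lemma 5.** *For every large integer $m$ there is a finite family $\mathcal T_m$ of flat subintervals of $[m,m+1]$, with disjoint interiors and total length at least $1/2$, such that*
$$|T|\ge\frac{\gamma}{8X_m}\quad\text{and}\quad|T|\ge\frac1{(2\log a_T)^2}\qquad(T\in\mathcal T_m). \tag{8}$$

*Proof.* Dyadic intervals are taken to be closed. Across an interval that is not flat, $\log a$ increases by more than $\gamma$.

For $i\ge0$, the set $L_i=\{t:2^{i/2}\le\log a(t)<2^{(i+1)/2}\}$ is an interval, possibly empty or degenerate. Consider the non-flat dyadic intervals of length $2^{-i}$ that meet $L_i$. At most four of them are not contained in $L_i$, and at most $2^{(i+1)/2}/\gamma$ are contained in it. The union $E$ of these intervals over all $i$ therefore has measure at most
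$$\sum_{i\ge0}2^{-i}\big(4+2^{(i+1)/2}/\gamma\big)<\infty.$$
Take $m$ so large that $\log a(m)\ge1$ and $E\cap[m,m+1]$ has measure at most $1/4$.

Choose $j$ with $\gamma/(8X_m)<2^{-j}\le\gamma/(4X_m)$. At most $X_m/\gamma$ dyadic subintervals of $[m,m+1]$ of length $2^{-j}$ are not flat. Their union $E'$ has measure at most $1/4$.

For irrational $t\in[m,m+1]\setminus(E\cup E')$, let $T(t)$ be the largest flat dyadic subinterval of $[m,m+1]$ containing $t$. Since $t\notin E'$, this interval exists and $|T(t)|\ge2^{-j}$. Let $i$ be such that $t\in L_i$. Since $t\notin E$,
$$|T(t)|\ge2^{-i}\ge(\log a(t))^{-2}\ge(2\log a_{T(t)})^{-2}.$$
By maximality, distinct intervals $T(t)$ have disjoint interiors. They form the required family. ∎

## 5. The set and the measure

Fix an integer $m_0\ge1$, as large as we please, such that:

- Lemma 5 applies to every $m\ge m_0$;
- $B(t)\ge t+1$ for $t\ge m_0$;
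- $a_T|T|\ge800$ for all $T\in\mathcal T_m$ with $m\ge m_0$, which is possible by (8).

Below, $C\ge1$ denotes constants depending only on $f$, $\Omega$ and $m_0$. Constants $C_\eta$ may also depend on $\eta$.

### Edges

For $m\ge m_0$, an *edge from $m$* is a pair $e=(T,z)$ with $T\in\mathcal T_m$ and $z\in Z_T$. Let $\mathcal E_m$ be the finite set of these edges. Write
$$a_e=a_T,\qquad\ell_e=|T|,\qquad k(e)=k(z),\qquad D_e=D(z,30/a_e),$$
and let $\varphi_e:D(k(e),10)\to D_e$ be the map from Proposition 4(v). By Proposition 4(i), the doubled discs $D(z,60/a_e)$, $e\in\mathcal E_m$, are pairwise disjoint. They lie in $D(m,5)$ and in the half-plane $\operatorname{Re}y>m$.

If $T=[\alpha,\beta]$, convexity gives $B(\beta)\le B(0)+\beta a(\beta)\le B(0)+2(m+1)a_e$. So Proposition 4(iii) yields
$$m+1\le B(m)<k(e)\le Ca_em. \tag{9}$$

Give the edge $e=(T,z)$ the weight
$$p_e=\frac{|T|}{\sum_{T'\in\mathcal T_m}|T'|}\cdot\frac1{\#Z_T}.$$
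The weights sum to $1$ over $\mathcal E_m$. The edges with a given interval $T$ have total weight at most $2|T|$. By Proposition 4(ii) and (8),
$$p_e\le\frac C{a_e^2\ell_e}\le\frac{C(\log a_e)^2}{a_e^2}. \tag{10}$$

The next lemma is the analogue of the two-regime count in [BaK].

**Lemma 6.** *Let $e\in\mathcal E_m$, $y\in D_e$ and $s\ge1/(2a_e)$. The total weight of the edges $e'\in\mathcal E_m$ with $D_{e'}\cap D(y,s)\ne\emptyset$ is at most $C\min\{s,\ s^2/\ell_e\}$.*

*Proof.* Let $T$ be the interval of $e$, so that $\operatorname{Re}y\in\frac12T$.

Suppose that $s\le\ell_e/4$. Then only edges with interval $T$ contribute. Their centres are $(120/a_e)$-separated and lie in $D(y,61s)$, so there are at most $C(a_es)^2$ of them. By (10), their total weight is at most $Cs^2/\ell_e$, and $s^2/\ell_e\le s$.

Suppose that $s>\ell_e/4$. If an edge with interval $T'\ne T$ contributes, then $|T'|<4s$, because $\operatorname{Re}y$ has distance at least $|T'|/4$ from $\frac12T'$. So all contributing intervals, including $T$, have length less than $4s$ and lie in $[\operatorname{Re}y-5s,\operatorname{Re}y+5s]$. The total weight is at most $20s$, and $s\le4s^2/\ell_e$. ∎

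### Paths

Let $\Sigma$ be the compact space of sequences $\omega=(e_0,e_1,\dots)$ with $e_n\in\mathcal E_{m_n}$ and $m_{n+1}=k(e_n)$. Let $\mathbb P$ be the probability measure on $\Sigma$ that gives the cylinder $[e_0,\dots,e_{n-1}]$ the mass
$$P_n=p_{e_0}\cdots p_{e_{n-1}}.$$
Along a path we write
$$a_n=a_{e_n},\qquad\ell_n=\ell_{e_n},\qquad d_n=\prod_{j<n}\frac1{2a_j},\qquad\Phi_n=\varphi_{e_0}\circ\dots\circ\varphi_{e_{n-1}}.$$
Here $\Phi_0$ is the identity.

By (9), the sequence $m_n$ is strictly increasing, so $a_j\ge a(m_0+j)$. Thus $a_j\to\infty$ uniformly over all paths. Also $a_j\ge800$. Hence, for all $c,\eta>0$,
$$\sup_{\omega,n}\ \prod_{j<n}\big(c\,(\log a_j)^2a_j^{-\eta}\big)<\infty. \tag{11}$$
Indeed, the factors are uniformly bounded, and they are at most $1$ beyond an index that does not depend on $\omega$. From (10) and (11) we get
$$P_n\le C_\eta\, d_n^{\,2-\eta}\qquad\text{for every }\eta>0. \tag{12}$$

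The map $\Phi_n$ is defined on $D(m_n,10)$. By Proposition 4(v),
$$d_n|y-y'|\le|\Phi_n(y)-\Phi_n(y')|\le400^{-n}|y-y'|. \tag{13}$$
The compact sets $\Phi_n(\overline D(m_n,5))$ are nested and shrink to a point $x(\omega)$, which depends continuously on $\omega$. Put
$$K'=x(\Sigma),\qquad K=\exp K',\qquad\nu=x_*\mathbb P.$$
Since $\exp$ is locally bi-Lipschitz, $K$ and $K'$ have the same Hausdorff dimension and the same packing dimension. We also write $x_n(\omega)=\Phi_n^{-1}(x(\omega))$. This point equals $\varphi_{e_n}(x_{n+1}(\omega))$, so it lies in $D_{e_n}$.

## 6. Proof of Theorem 1

### Properties (a) and (b)

We have $\exp x_n\in\Omega$, $f(\exp x_n)=\exp x_{n+1}$ and $\operatorname{Re}x_n>m_n$. By (9) and the monotonicity of $B$, we have $m_n\ge B^n(m_0)$. This proves (a) with $r_0=\exp m_0$.

The domain $V_n=\exp\Phi_n(D(m_n,10))$ contains $\exp x(\omega)$, and its diameter tends to $0$ by (13). Its image $f^n(V_n)=\exp D(m_n,10)$ contains the circle of radius $\exp m_n$ about $0$. This proves (b).

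### The mass of a disc

Suppose that two paths $\omega$ and $\omega'$ first differ at index $j$. Then $x_j(\omega)\in D_{e_j}$, while $x_j(\omega')$ lies outside the double of this disc. By (13),
$$|x(\omega)-x(\omega')|\ge30\,d_j/a_j\ge d_{j+1},$$
where the quantities on the right refer to $\omega$.

Consequently, if $|x(\omega')-x(\omega)|<r\le d_n$, then $\omega'$ begins with $e_0,\dots,e_{n-1}$. By (13), we then also have $|x_n(\omega')-x_n(\omega)|<r/d_n$. The first fact gives
$$\nu\big(D(x(\omega),d_n)\big)\le P_n. \tag{14}$$
Both facts, together with Lemma 6 for $e=e_n$ and $y=x_n(\omega)$, give
$$\nu\big(D(x(\omega),r)\big)\le CP_n\min\Big\{s,\frac{s^2}{\ell_n}\Big\}\qquad\text{for }d_{n+1}\le r\le d_n,\quad s=\frac r{d_n}. \tag{15}$$

### Property (c)

By (12) and (14), $\nu(D(x(\omega),d_n))\le C_\eta d_n^{2-\eta}$ for every path and every $\eta>0$. Since $d_n\to0$, Lemma 2 gives $\dim_PK'=2$.

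### Property (d)

To use (15) we need a lower bound for $\ell_n$ in terms of $d_n$. We obtain it for almost every path from the following lemma.

**Lemma 7.** *Let $0<\eta<1$. For every integer $k\ge m_0$,*
$$\mathbb P(m_n=k\text{ for some }n)\le C_\eta k^{-1+\eta}.$$
*Moreover, $d_n\le C_\eta m_n^{-1+\eta}$ along every path.*

*Proof.* Suppose that a path has $m_n=k$, and let $T_j$ be the interval of $e_j$. The intervals in $\bigcup_m\mathcal T_m$ have disjoint interiors, and $B$ is monotone. So the open intervals $(B(\alpha),B(\beta))$, for $[\alpha,\beta]\in\bigcup_m\mathcal T_m$, are pairwise disjoint.

If $k>m_0$, Proposition 4(iii) now shows that $k$ determines $T_{n-1}$, and hence $m_{n-1}$. Repeat this argument until the value $m_0$ is reached, which happens only at time $0$. It follows that $k$ determines $n$, as well as $m_j$, $T_j$ and $a_j$ for all $j<n$.

All edges from $m_j$ with $k(e)=m_{j+1}$ have interval $T_j$. By Proposition 4(iv) there are at most $a_j\ell_j$ of them, so by (10) their total weight is at most $C/a_j$. Hence both the probability in question and $d_n$ are at most $\prod_{j<n}(C/a_j)$.

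On the other hand, (9) gives $k\le m_0\prod_{j<n}(Ca_j)$. Therefore, by (11),
$$k^{1-\eta}\prod_{j<n}\frac C{a_j}\le m_0\prod_{j<n}\big(C^2a_j^{-\eta}\big)\le C_\eta. \qquad ∎$$

Assume now that $q<\infty$, and let $0<\eta<1$. By (1), $\log B(t)\le t^{q+\eta}$ for large $t$. By convexity, $a(t)\le B(t+1)-B(t)\le B(t+1)$ for $t\ge m_0$. Since $q\ge1$, telescoping gives, for integers $L\ge m_0$,
$$\sum_{m=m_0}^{L}X_m\le L+\log a(L+1)\le C_\eta L^{q+\eta}.$$
Summing over dyadic blocks, we obtain $\sum_{m\ge m_0}X_m m^{-q-2\eta}<\infty$.

A path visits each integer at most once. So Lemma 7 gives
$$\int_\Sigma\ \sum_{n\ge0}\frac{X_{m_n}}{m_n^{\,q-1+3\eta}}\ d\mathbb P\le C_\eta\sum_{m\ge m_0}\frac{X_m}{m^{q+2\eta}}<\infty.$$
Hence, almost surely, $X_{m_n}\le m_n^{q-1+3\eta}$ for all large $n$. By (8) and the second statement of Lemma 7, we then have
$$\frac1{\ell_n}\le \frac{8X_{m_n}}{\gamma}\le C_\eta\,d_n^{-(q-1+3\eta)/(1-\eta)}.$$
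Let $0<\varepsilon<1$. Choosing $\eta$ small enough, we conclude that almost every path satisfies
$$\ell_n\ge d_n^{\,q-1+\varepsilon}\qquad\text{for all large }n. \tag{16}$$

Put $\theta=(1-\varepsilon)/(q+\varepsilon)\in(0,1)$, and fix a path satisfying (16). For small $r$, choose $n$ with $d_{n+1}\le r\le d_n$ and put $s=r/d_n$. We have
$$\min\{s,s^2/\ell_n\}\le s^{1+\theta}\ell_n^{-\theta}.$$
So (12), (15) and (16) give
$$\nu\big(D(x(\omega),r)\big)\le C_\varepsilon\,d_n^{\,2-\varepsilon}\Big(\frac r{d_n}\Big)^{1+\theta}d_n^{-\theta(q-1+\varepsilon)}=C_\varepsilon\,r^{1+\theta}\,d_n^{\,1-\varepsilon-\theta(q+\varepsilon)}=C_\varepsilon\, r^{1+\theta}.$$
By Lemma 2, $\dim_HK'\ge1+\theta$. Letting $\varepsilon\to0$ proves (d), and completes the proof of Theorem 1. ∎

## 7. Proofs of the main results

**Proof of Theorem A and Corollary B.** Take $R=1$ and $\Omega=\{|f|>1\}$. For large $r$, the function $M(r)$ of Section 2 is the maximum modulus of $f$, and (3) holds because $f$ is transcendental.

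There is at most one *exceptional point*, that is, a point with finite backward orbit. Apply Theorem 1 with $r_0\ge R_0$, and with $r_0$ larger than the modulus of the exceptional point if there is one. By (a), $K\subset A(f)$ and $K$ contains no exceptional point.

If an open set $N$ meets $J(f)$, then every compact set without exceptional points is contained in $f^n(N)$ for large $n$. This is the blowing-up property; see [Be1, RS2]. Since $A(f)$ is backward invariant, we get $K\subset f^n(A(f)\cap N)$. Locally Lipschitz maps do not increase Hausdorff or packing dimension, so parts 1 and 2 follow from (c) and (d).

Suppose that $K$ meets $F(f)$. By (b) and the invariance of $F(f)$, the Fatou set contains arbitrarily large circles centred at $0$. As $J(f)\neq\emptyset$, one of them surrounds a point of $J(f)$, and so lies in a multiply connected Fatou component.

Under the hypothesis of part 3 we therefore have $K\subset J(f)$. Hence $K\subset f^n(A(f)\cap J(f)\cap N)$, which proves part 3. Corollary B follows because $q=1$ for functions of finite order. ∎

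**Proof of Theorem C.** Condition (3) holds for every direct tract [BRS, Theorem 2.1]. For large $r_0$ we have $M^n(r_0)\to\infty$. So Theorem 1 gives a set $K\subset I(f)$ with the stated dimensions.

The Poisson inequality for the nonnegative subharmonic function $U-\log R$ gives
$$\log M(r)\le3T(2r,f)+O(1),$$
where $T(r,f)$ is the Nevanlinna characteristic. Hence $q=1$ if $f$ has finite order.

Finally, suppose that $z\in K\cap F(f)$. Then $f^n\to\infty$ uniformly on a disc $N\subset F(f)$ about $z$. For large $n$, we have $|f|>R$ on the connected set $f^n(N)$, so this set avoids $\partial\Omega$. It contains $f^n(z)\in\Omega$, and therefore lies in $\Omega\cap F(f)$. By (b), $\Omega\cap F(f)$ then contains arbitrarily large circles centred at $0$. If this is excluded, then $K\subset I(f)\cap J(f)$. ∎
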